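\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\dist}{dist}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\hT}{\widehat{T}}

\begin{document}
\title{Polynomial identities, random shapes, local limits,\\ Regev's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Regev conjectured that the codimensions of an associative algebra with a polynomial identity are asymptotic to $Cn^t\alpha^n$, with $t$ a half-integer. We find the exact order of growth of the codimensions of every finite-dimensional algebra in characteristic zero, associative or not. It is $n^t\alpha^n$, where $\alpha$ is algebraic and $t$ is a half-integer that depends periodically on $n$. The number $t$ is constant for Jordan, alternative, simple, and unital algebras, but we show by example that it is not constant in general. The argument treats the Young diagrams in the cocharacter as values of a random variable, and estimates its law by a Gaussian with a polynomial weight, confined by the walls of a polytope.
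\end{abstract}

In how many linearly independent ways can one multiply $n$ elements of an algebra, using each of them once? For a field there is one way. For $2\times2$ matrices the number of ways has order $n^{-3/2}4^n$ \cite{Regev:matrices}. In general, let $A$ be an algebra, not necessarily associative, over a field $F$ of characteristic zero. Each way to order and bracket $x_1,\ldots,x_n$ defines an $n$-linear map $A^n\to A$. These maps span a space $W(n)$, and $c_n=\dim W(n)$ is called the $n$th \emph{codimension} of $A$.

For associative algebras with a polynomial identity, Regev conjectured that $c_n\sim Cn^t\alpha^n$ with $t\in\frac12\Z$. Giambruno and Zaicev proved that the exponent $\alpha=\lim c_n^{1/n}$ exists and is an integer \cite{GZ:book}. Berele and Regev \cite{BR:capelli,Berele:hook} proved the conjecture for unital algebras. Their work, together with \cite{GZ:monotone}, gives $c_n\asymp n^t\alpha^n$ in the non-unital case, where $\asymp$ means that the ratio lies between two positive constants for large $n$. The number $t$ is interpreted in \cite{AJK:part}.

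Much less is known without associativity. The exponent exists for finite-dimensional Lie algebras \cite{Zaicev:lie}, for Jordan and alternative algebras \cite{GSZ:nonassoc}, and for simple algebras \cite{GZ:super}, but these results do not determine the polynomial factor. The exponent need not be an integer \cite{GMZ:growth}, and in infinite dimension it need not exist \cite{Zaicev:existence}. For a general finite-dimensional algebra, even its existence is stated as an open problem in \cite{RZ:graded}.

We determine the growth, polynomial factor included, for all finite-dimensional algebras.

\begin{theorem}\label{th:main}
Let $A$ be a finite-dimensional, non-nilpotent algebra over a field of characteristic zero. There are an algebraic number $\alpha\ge1$, an integer $p\ge1$, and numbers $t_0,\ldots,t_{p-1}\in\frac12\Z$ such that
$$c_n\asymp n^{t_\rho}\alpha^n\qquad\text{for } n\equiv\rho\pmod p.$$
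If $\alpha=1$, then each $t_\rho$ is an integer.
\end{theorem}

\begin{theorem}\label{th:period}
The numbers $t_\rho$ are all equal if $A$ is Jordan or alternative, if $A^2=A$ (for instance if $A$ is simple or unital), or if the two-sided annihilator of $A$ is zero. On the other hand, there is a $7$-dimensional algebra with $c_n\asymp n^3$ for odd $n$ and $c_n\asymp n^2$ for even $n$.
\end{theorem}

Thus Regev's conjecture is false for finite-dimensional algebras in general, even up to bounded factors, and periodicity is the only way in which that weaker form can fail. We do not prove that $c_n/n^{t_\rho}\alpha^n$ converges in each residue class; see Section~\ref{s:open}.

We take our point of view from Kuperberg \cite{Kuperberg:words}. He reads the isotypic decomposition of a tensor power as a random Young diagram, with probabilities proportional to dimensions, and he explains its law as a local limit theorem altered by a polynomial weight and by walls. In Section~\ref{s:local} we carry this over to subalgebras of the tensor algebra. There the walls bound an arbitrary rational polytope, and the center of the Gaussian can be pressed against them. (Sums of the same kind, centered at a rectangular diagram, go back to Regev \cite{Regev:strips} and underlie \cite{BR:capelli}.) In Section~\ref{s:traces} we compare $W(n)$ from above and below with algebras of traces. That section borrows admissible sets of simple components from Giambruno and Zaicev \cite{GZ:book}, the absorption of traces by alternation from Razmyslov \cite{Razmyslov:book}, and the use of a maximal number of radical factors from Kemer \cite{Kemer:book}. Section~\ref{s:count} proves the two theorems.

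\section{Local limits}\label{s:local}

Extension of scalars does not change $c_n$, so we assume that $F$ is algebraically closed. Let $d=\dim A$. We allow $A$ to have a finite set $\Omega$ of bilinear products, which we may assume is closed under reversing the two arguments. A monomial is then a rooted binary tree whose vertices are labelled by $\Omega$ and whose leaves are labelled by distinct variables. Constants implied by $\asymp$, $\lesssim$, and $O(\cdot)$ never depend on $n$.

\subsection{Random shapes}

The space $W(n)\subset A\otimes(A^*)^{\otimes n}$ is a representation of $S_n$. If $m_\lambda$ is the multiplicity of the irreducible representation of shape $\lambda\vdash n$, and $f_\lambda$ is its dimension, then
$$c_n=\sum_\lambda m_\lambda f_\lambda .$$
We think of $m_\lambda f_\lambda/c_n$ as the probability of $\lambda$. By Schur--Weyl duality, $\lambda$ has at most $d$ parts and $m_\lambda$ is bounded by a polynomial in $n$. Also $f_\lambda\le e^{nH(\lambda/n)}$, where $H(x)=-\sum_a x_a\log x_a$. Therefore, for any $\alpha$ and any $\epsilon>0$, the shapes with $H(\lambda/n)\le\log\alpha-\epsilon$ contribute exponentially less than $\alpha^n$. We call such contributions \emph{negligible}.

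Suppose that $\lambda\vdash n$ has exactly $r$ parts, each at least $\epsilon n$. The reflection principle gives the formula
$$f_\lambda=\frac{n!\,\prod_{a<a'\le r}(\lambda_a-\lambda_{a'}+a'-a)}{\prod_{a\le r}(\lambda_a+r-a)!},$$
and then Stirling's approximation gives
\begin{equation}\label{e:stirling}
f_\lambda\asymp n^{-(r^2-1)/2}\,e^{nH(\lambda/n)}\prod_{a<a'\le r}(1+\lambda_a-\lambda_{a'}).
\end{equation}
If $\nu$ is a fixed partition with $b$ boxes below row $r$, then
\begin{equation}\label{e:tail}
f_{\lambda+\nu}\asymp n^b f_\lambda .
\end{equation}
For $b=0$ this follows from \eqref{e:stirling}. The general case follows from the hook-length formula, because the boxes below row $r$ alter boundedly many of the other hooks, each by a bounded factor.

A \emph{form algebra} $T$ is a sequence of $S_n$-stable spaces $T(n)\subset(A^*)^{\otimes n}$, with $T(0)=F$, which is closed under products in disjoint sets of variables. It is \emph{trivial} if $T(n)=0$ for all $n>0$. Let $T^D(n)$ be the span of the $n$-linear forms $\tau\phi$, where $\tau$ is in $T$ and $\phi$ is any multilinear form in at most $D$ other variables.

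If we substitute $x_1,\ldots,x_d$ for the variables, with repetitions, then $T$ becomes a graded, $\GL_d$-stable subalgebra $\hT$ of the polynomial ring $F[A^d]$, and $T^D$ becomes a finitely generated $\hT$-module. By Schur--Weyl duality, the multiplicity $m_\lambda(T)$ is the dimension of the $\lambda$-weight space of $\hT^U$, where $U\subset\GL_d$ is the upper unitriangular group. The same holds for $T^D$.

We say that $T$ is \emph{finitely generated} if $\hT$ is. In this case we can use the theorem of Had\v ziev and Grosshans \cite{Grosshans:book}: the algebra $\hT^U$ is finitely generated, and the $U$-invariants of a finitely generated equivariant $\hT$-module form a finitely generated $\hT^U$-module. So for each $D$ there is a finite list of partitions $\nu$, the weights of the module generators, such that
\begin{equation}\label{e:module}
m_\lambda(T^D)\le\sum_\nu m_{\lambda-\nu}(T)\qquad\text{for all }\lambda .
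\end{equation}

\subsection{The Gaussian and its walls}

For example, let $d=2$. If $T$ is generated by the determinant, then the only shape is $(n/2,n/2)$, and $\dim T(n)$ is a Catalan number, of order $n^{-3/2}2^n$ for even $n$. If $T$ consists of all forms, then the shape spreads over $\sqrt n$ values. The multiplicity and the product in \eqref{e:stirling} each supply another factor of $\sqrt n$, and the total is $2^n$. The general case is similar, except that a direction can have any of the three scales $1$, $\sqrt n$, and $n$.

\begin{theorem}\label{th:local}
Let $T$ be a non-trivial, finitely generated form algebra. Let $r$ be the greatest number of parts of a shape of $T$, and let $P$ be the closure of the set of normalized shapes $\lambda/|\lambda|$. Then $P$ is a rational polytope, and $H$ attains its maximum on $P$ at a unique point $q$, which has exactly $r$ non-zero coordinates. The number $\alpha=e^{H(q)}$ is algebraic. There is a $t\in\frac12\Z$, which is an integer if $\alpha=1$, such that
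$$\dim T(n)\lesssim n^t\alpha^n$$
for all $n$, and $\dim T(n)\asymp n^t\alpha^n$ for the multiples $n$ of some positive integer.
\end{theorem}

\begin{proof}
Choose finitely many generators of $\hT^U$ which are weight vectors, with weights $v_i\ne0$, and write $\lambda(k)=\sum_ik_iv_i$. Since $\hT^U$ is a domain, $\lambda(k)$ is a shape of $T$ whenever the $k_i$ are non-negative integers. So $P$ is the convex hull of the points $v_i/|v_i|$, which we regard as points of $\R^r$. The maximum $q$ is unique by strict concavity. Its coordinates are positive, because $P$ contains a point with positive coordinates and $-x\log x$ has infinite slope at $0$.

Define the linear function $\ell(x)=\sum_ax_a\log(\alpha q_a)$. For a probability vector $x$,
\begin{equation}\label{e:entropy}
H(x)=\log\alpha-\ell(x)-\sum_ax_a\log\frac{x_a}{q_a},
\end{equation}
and the last sum lies between two positive multiples of $|x-q|^2$. It follows that $\ell(q)=0$ and $\ell\ge0$ on $P$.

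Let $\Lambda$ be the lattice of integer vectors in the span of the smallest face of $P$ that contains $q$. Then $\ell$ vanishes on $\Lambda$. So $z=\alpha q$ is a positive vector in the span of $\Lambda$, and $\prod_az_a^{v_a}=1$ for all $v\in\Lambda$. If $z'$ is another such vector, then $\sum_a(z_a-z'_a)(\log z_a-\log z'_a)=0$, so $z'=z$. Thus $\{z\}$ is a semialgebraic set defined over $\mathbb Q$. Its coordinates are algebraic, and so is $\alpha=\sum_az_a$.

The standard monomials in the generators, for any term order, are a basis of $\hT^U$. Their exponent vectors form a set which is closed under decreasing a coordinate. Such a set is a finite disjoint union of pieces $k^0+\N^I$, where $I$ is a set of indices, and it contains each of the sets $\N^I$. Let
$$Z_I(n)=\sum_{k\in\N^I,\ |\lambda(k)|=n}f_{\lambda(k)} .$$
Then $\dim T(n)\ge Z_I(n)$. Conversely, by \eqref{e:tail}, the piece $k^0+\N^I$ contributes $O(Z_I(n-|\lambda(k^0)|))$ to $\dim T(n)$, apart from a negligible amount. The whole piece is negligible unless $q$ lies in the cone spanned by $\{v_i\}_{i\in I}$. Since the normalized shapes are dense in $P$, at least one of these cones contains $q$. It therefore suffices to prove the two estimates for $Z_I(n)$ when
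$$Q=\{\kappa\in\R_{\ge0}^I : \lambda(\kappa)=q\}$$
is not empty.

Let $\delta$ be the dimension of the polytope $Q$. Divide $I$ into three sets:
\begin{itemize}
\item $I_0$ consists of the $i$ such that $\kappa_i>0$ somewhere on $Q$; these have $\ell(v_i)=0$.
\item $I_1$ consists of the other $i$ with $\ell(v_i)=0$.
\item $I_2$ consists of the $i$ with $\ell(v_i)>0$.
\end{itemize}
Put $s=|I_0|+|I_1|$. For $a<a'\le r$, let $w_{aa'}=1$ if $v_{ia}>v_{ia'}$ for some $i\in I_0$. Otherwise let $w_{aa'}=\frac12$ if this happens for some $i\in I_1$, and let $w_{aa'}=0$ in the remaining case. We claim that the exponent for $Z_I$ is
\begin{equation}\label{e:t}
t_I=-\frac{r^2-1}2+\frac{s-1+\delta}2+\sum_{a<a'}w_{aa'} .
\end{equation}
We need only consider $\lambda=\lambda(k)$ with $\lambda/n$ near $q$. By \eqref{e:stirling} and \eqref{e:entropy}, the term $f_\lambda$ then lies between constant multiples of two expressions of the form
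\begin{equation}\label{e:gauss}
\alpha^nn^{-(r^2-1)/2}\,e^{-\ell(\lambda)}\,e^{-c|\lambda-nq|^2/n}\prod_{a<a'}(1+\lambda_a-\lambda_{a'}),
\end{equation}
with two values of $c>0$. Note that $\lambda_a-\lambda_{a'}$ is a linear function of $k$ with non-negative coefficients.

For the upper bound we use Hoffman's inequality \cite{Hoffman}, which in this case says that $\dist(k,nQ)\le C|\lambda(k)-nq|$ for all $k\ge0$. Group the vectors $k$ by their restriction $k''$ to $I_2$, and by the integer $u\ge1$ such that $u-1\le\dist(k,nQ)/\sqrt n<u$. In one group, the other $s$ coordinates lie on a hyperplane and within $u\sqrt n$ of $nQ$. So the group has $O(u^sn^{(s-1+\delta)/2})$ members. The factor $1+\lambda_a-\lambda_{a'}$ is $O(n)$, $O(u\sqrt n)$, or $O(1+|k''|)$, according as $w_{aa'}$ is $1$, $\frac12$, or $0$. The two exponential factors in \eqref{e:gauss} have product at most $e^{-c'|k''|-c'(u-1)^2}$ for some $c'>0$. The sum over $k''$ and $u$ converges, so $Z_I(n)\lesssim n^{t_I}\alpha^n$.

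For the lower bound we take $k''=0$. Let $Q'$ be a closed $\delta$-dimensional ball in the relative interior of $Q$. In the hyperplane $\sum_i\eta_i|v_i|=0$ of $\R^{I_0\cup I_1}$, let $E$ be a closed ball on which all coordinates in $I_1$ are positive. The convex set $nQ'+\sqrt nE$ lies in the hyperplane $\sum_ik_i|v_i|=n$. It has volume of order $n^{(s-1+\delta)/2}$ there, and it contains a ball with radius of order $\sqrt n$. If $n$ is a multiple of $|v_i|$ for a fixed $i\in I_0$, then the hyperplane contains an integer point, so the number of integer points in the convex set has the same order as its volume. At each of them $k_i\asymp n$ for $i\in I_0$ and $k_i\asymp\sqrt n$ for $i\in I_1$, while $\ell(\lambda)=0$ and $|\lambda-nq|=O(\sqrt n)$. Now \eqref{e:gauss} gives $Z_I(n)\gtrsim n^{t_I}\alpha^n$.

Finally, if $\alpha=1$, then $r=1$ and $\delta=s-1$, so $t_I$ is an integer.
\end{proof}

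\section{Trees and traces}\label{s:traces}

The plan of this section is to show that a large monomial is a combination of small ones with traces as coefficients, and that those traces can be put back. The first step is to choose the period $p$.

\subsection{The period}

A \emph{context} is a monomial with one distinguished leaf, called the hole. Its \emph{degree} is the number of other leaves. When these leaves receive values in $A$, the context becomes a linear operator on $A$. Let $B_k\subset\End(A)$ be the span of the values of the contexts of degree $k$, so that $B_0=F$ and $B_kB_l\subset B_{k+l}$. Given $p$, let
$$B=\sum_{m\ge0}B_{pm},$$
and let $J$ be the radical of this algebra. We call the elements of each $B_{pm}$ \emph{homogeneous}, although the sum need not be direct. A simple $B$-module is \emph{active} if some $B_{pm}$ with $m\ge1$ acts on it non-trivially.

\begin{lemma}\label{l:period}
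One can choose $p$ so that every active simple module $V$ has these properties.
\begin{itemize}
\item[(a)] The map $B_p\to\End(V)$ is onto.
\item[(b)] There is a $Y\in B_p$ which acts as the identity on $V$, such that $Y\beta-\sigma Y^{m+1}\in J$ whenever $\beta\in B_{pm}$ acts on $V$ as the scalar $\sigma$.
\item[(c)] No ratio of two distinct non-zero eigenvalues of $Y$ is a root of unity.
\end{itemize}
\end{lemma}

\begin{proof}
Begin with a $p$ that minimizes $\dim B$. Then $B$ does not change when we replace $p$ by a multiple.

Let $V$ be active. The homogeneous elements of positive degree span an ideal, so their images span $\End(V)$. A matrix algebra has a multilinear central polynomial, one whose values are scalars and are not all zero \cite{Razmyslov:book}. Evaluating it on such elements, we find that some $B_{pk}$ with $k\ge1$ contains an element that acts as the identity on $V$. The images of $B_{pkm}$ in $\End(V)$ therefore increase with $m$. Their sum is the image of $B$, so they equal $\End(V)$ for large $m$. After replacing $p$ by a multiple, we may assume that $B_{pm}$ maps onto $\End(V)$ for all $m\ge1$ and all active $V$. The set of active modules has not changed.

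Let $V'$ be any active module. Suppose first that a homogeneous element vanishes on $V'$ but not on $V$. Multiplying on both sides by $B_p$ and adding, we obtain a homogeneous element which is $0$ on $V'$ and $1$ on $V$.

If there is no such element, say that $V'$ is \emph{linked} to $V$. Then for $m\ge1$ the action of $\beta\in B_{pm}$ on $V$ is a linear function $\psi_m$ of its action on $V'$. The maps $\psi_m:\End(V')\to\End(V)$ are onto, and $\psi_m(X)\psi_l(X')=\psi_{m+l}(XX')$. Hence $\psi_1(1)$ is a scalar $c$, and $\psi_m=c^{m-1}\psi_1$. Since $\psi_2\ne0$, we have $c\ne0$, and $\psi_1/c$ is an algebra isomorphism. So we can identify $V'$ with $V$ in such a way that each $\beta\in B_{pm}$ acts on $V'$ as $\xi^m$ times its action on $V$, where $\xi=1/c$. If two linked modules have factors $\xi$ and $\xi'$ with $\xi^k=\xi'^k$, then they are isomorphic as modules over $\sum_mB_{pkm}=B$.

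Take a product of the elements found above for the unlinked active modules, together with an element of $B_p$ that is $1$ on $V$. The result $Y$ is homogeneous, is $1$ on $V$, and is $0$ on every simple module that is not linked to $V$. Replace these elements $Y$, one for each $V$, by powers that have a common degree, and take that degree as the new $p$. Then $Y$ acts on each linked module by its factor $\xi$, which proves (c). The element in (b) acts as zero on every simple module, so it lies in $J$.
\end{proof}

We fix this $p$ from now on. List the simple $B$-modules as $V_j$, and call the indices $j$ \emph{colors}. For active $j$, let $Y_j$ be given by the lemma. Choose orthogonal idempotents $e_j\in B$ with sum $1$, such that $e_j$ is $1$ on $V_j$ and $0$ on the other simple modules. We will use the fact that
\begin{equation}\label{e:ideal}
e_j\in B\beta B\quad\text{whenever $\beta\in B$ is non-zero on }V_j .
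\end{equation}
Indeed, $e_j\in B\beta B+J$, and $e_j$ equals all of its powers, while $J$ is nilpotent.

For a set $S$ of colors, let $T_S$ be the form algebra generated by the traces $\Tr_{V_j}X$, where $j\in S$ and $X$ is a context whose degree is a positive multiple of $p$. If $T_S$ is non-trivial and finitely generated, we write $r_S$, $P_S$, $q_S$, $\alpha_S$, and $t_S$ for the data of Theorem~\ref{th:local}.

\subsection{Removing traces}

Fix a residue $\rho$ modulo $p$. A \emph{marked tree} is a monomial in which some elements of $B$, the \emph{marks}, have been inserted along the edges. It defines a multilinear map in the evident way. Its degree is its number of leaves.

Let $\pi=(h_1,\ldots,h_m)$ be a list of positive integers, possibly empty. A \emph{$\pi$-tree} is a marked tree $\Theta$ of degree congruent to $\rho$, with disjoint sets of \emph{special} leaves of sizes $h_1,\ldots,h_m$. Let $\Alt\Theta$ be the result of alternating over each of these sets. A set $S$ of colors is \emph{$\pi$-admissible} if there is a $\pi$-tree with $\Alt\Theta\ne0$ which has every $e_j$, $j\in S$, among its marks. For $n\equiv\rho$, let $W_\pi(n)\subset W(n)$ be the span of the maps $\Alt\Theta$, where $\Theta$ is an unmarked $\pi$-tree of degree $n$.

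\begin{proposition}\label{p:remove}
If $S$ is a maximal $\pi$-admissible set, then $T_S$ is finitely generated. There is a $D$ such that
$$W_\pi(n)\subset\sum_SA\otimes T_S^D(n)$$
for all $n\equiv\rho$, where $S$ ranges over the maximal $\pi$-admissible sets.
\end{proposition}

\begin{proof}
We use the following consequence of the Cayley--Hamilton and Nagata--Higman theorems \cite{Procesi:invariants,Razmyslov:book}. There is an $N$ such that, for $d\times d$ matrices, the product $X_1\cdots X_N$ is identically equal to a linear combination of expressions
$$\Tr(u_1)\cdots\Tr(u_s)\,u_0,\qquad s\ge1 .$$
Here $u_0,\ldots,u_s$ are words which together use each $X_i$ once, and only $u_0$ may be empty.

A sequence of consecutive vertices on a path from the root to a leaf is a \emph{clean run} if there are no marks between them, and if the branches that leave the path at these vertices have no marks and no special leaves. Each mark or special leaf obstructs at most one place along a given path, and a binary tree with many leaves has a long path. So if the number of marks and special leaves is bounded, then every tree $\Theta$ of large enough degree has a clean run of $Np+1$ vertices.

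Set one end vertex of the run aside. Along the rest, consider the partial sums of the degrees of the branches. Some $N+1$ of these $Np+1$ sums are congruent modulo $p$. Thus part of the run is a product $X_1\cdots X_N$ of contexts whose degrees are positive multiples of $p$.

Let $S$ be any set of colors and let $e=\sum_{j\in S}e_j$. For any word in the $X_i$, telescoping shows that
$$X_{i_1}\cdots X_{i_l}-eX_{i_1}e\cdots eX_{i_l}e$$
is a sum of terms with at most $l+1$ marks each, one of which is an $e_j$ with $j\notin S$. Moreover, for $l\ge1$, a composition series of the $B$-module $A$ shows that
$$\Tr_A(eX_{i_1}e\cdots eX_{i_l}e)=\sum_{j\in S}[A:V_j]\Tr_{V_j}(X_{i_1}\cdots X_{i_l}),$$
which lies in $T_S$. Now insert the idempotents $e$ in $X_1\cdots X_N$, apply the matrix identity to the operators $eX_ie$, and remove the idempotents again. The result is an identity
\begin{equation}\label{e:step}
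\Theta=\sum_i\tau_i\Theta_i+\sum_i\tau'_i\Theta'_i .
\end{equation}
The coefficients $\tau_i$ and $\tau_i'$ lie in $T_S$ and involve no special variables, and each $\tau_i$ has positive degree. Each tree on the right has all of the marks and special leaves of $\Theta$, and the same degree modulo $p$. The trees $\Theta_i$ have no new marks. Each $\Theta'_i$ has at most $N+1$ new marks, including some $e_j$ with $j\notin S$.

To prove the inclusion, we show that for each $S$ and $g$ there is a $D$ with this property. If a $\pi$-tree $\Theta$ has at most $g$ marks, including all $e_j$ with $j\in S$, then $\Alt\Theta$ lies in the sum of the spaces $A\otimes T_{S'}^D$ over the maximal $\pi$-admissible sets $S'\supset S$. The case $S=\emptyset$, $g=0$ is the one that we want.

We use downward induction on $S$. If $S$ is not $\pi$-admissible, then $\Alt\Theta=0$. Otherwise choose $D$ to be at least the constants for the pairs $(S\cup\{j\},g+N+1)$ with $j\notin S$, and so large that \eqref{e:step} applies in degrees above $D$. The assertion is trivial in degrees up to $D$. In higher degrees, alternate both sides of \eqref{e:step}. The terms $\Theta'_i$ are covered by the induction on $S$, and the terms $\Theta_i$ by a second induction on the degree. The coefficients do no harm, because $T_S\subset T_{S'}$.

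Finally let $S$ be maximal, let $j\in S$, and let $X$ be a context whose degree is a large multiple of $p$. Treat its hole as the only special leaf and apply \eqref{e:step}:
$$\Tr_{V_j}X=\sum_i\tau_i\Tr_{V_j}\Theta_i+\sum_i\tau'_i\Tr_{V_j}\Theta'_i .$$
Each $\Theta_i$ is a context of positive degree, since it retains the vertex that we set aside. So the first sum is a polynomial in traces of lower degree.

The second sum vanishes. Otherwise some value $\beta\in B$ of some $\Theta'_i$ is non-zero on $V_j$. Take a $\pi$-tree that shows $S$ to be admissible. By \eqref{e:ideal}, we can replace its mark $e_j$ by three marks and a copy of $\Theta_i'$ in new variables, in the order $e_j\gamma\Theta'_i\gamma'$, so that its alternation remains non-zero. The degree is unchanged modulo $p$, and the new tree has a mark of a color outside of $S$. This contradicts maximality. Hence $T_S$ is generated by traces of bounded degree.
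\end{proof}

\subsection{Inserting traces}

The converse must produce polynomials of exactly the given degree $n$. Here the marks are an obstacle, since an idempotent need not be homogeneous. We replace them by powers of the elements $Y_j$.

\begin{proposition}\label{p:insert}
Let $S$ be $\pi$-admissible, with $T_S$ non-trivial and finitely generated. Suppose that every entry $h_i$ of $\pi$ exceeds $r_S$, and let $b=\sum_i(h_i-r_S)$. Then
$$c_n\gtrsim n^{b+t_S}\alpha_S^n\qquad\text{for } n\equiv\rho\pmod p .$$
\end{proposition}

\begin{proof}
Colors that are not active contribute no traces, so we remove them from $S$.

\emph{Step 1: a homogeneous tree.} By \eqref{e:ideal} with $\beta=Y_j^d$, there is a $\pi$-tree with non-zero alternation and with one distinguished mark $Y_j^d$ for each $j\in S$. Expand the other marks into values of contexts, keep one non-zero term, and give suitable constant values to the leaves that are not special. We obtain an expression $G((\beta_j)_{j\in S})$ which is multilinear in the distinguished marks $\beta_j$, which is an alternated function of the special variables, and which is non-zero when $\beta_j=Y_j^d$.

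Let each $y_j$ be a product, possibly empty, of homogeneous elements of $J$. Choose these products with the greatest total number of factors, subject to the condition that
$$\Gamma(m)=G\bigl((y_jY_j^{m_j})_j\bigr)$$
is non-zero for some $m$ with all $m_j\ge d$. The maximum exists because $J$ is nilpotent. Absorb the $y_j$ into $G$. Then $G$ is a combination of monomials of a single degree $n_0\equiv\rho$, counting the constant leaves but not the marks $\beta_j$.

Suppose that $\beta_j\in B_{pl_j}$ acts on $V_j$ as a scalar $\sigma_j$. By Lemma~\ref{l:period}(b), the difference $Y_j\beta_j-\sigma_jY_j^{l_j+1}$ is a homogeneous element of $J$. By maximality,
\begin{equation}\label{e:scalar}
G\bigl((Y_j\beta_jY_j^{m_j})_j\bigr)=\Gamma\bigl((l_j+1+m_j)_j\bigr)\prod_j\sigma_j\qquad\text{if all } m_j\ge d .
\end{equation}

\emph{Step 2: contexts that act as traces.} Let $k=\dim V_j$. Choose $z_1,\ldots,z_{k^2}\in B_p$ whose images are a basis of $\End(V_j)$, and let $\det$ be the alternating form on $\End(V_j)$ that equals $1$ on this basis. In terms of matrix units, an entry of a matrix $Z$ is given by $Z_{aa'}1=\sum_cE_{ca}ZE_{a'c}$. So by Lemma~\ref{l:period}(a) there is an expression
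$$\Delta(Z_1,\ldots,Z_{k^2})=\sum\gamma_0Z_1\gamma_1\cdots Z_{k^2}\gamma_{k^2},$$
with all coefficients $\gamma_i$ in $B_p$, which acts on $V_j$ as the scalar $\det(Z_1,\ldots,Z_{k^2})$. Left multiplication by $X$ on $\End(V_j)$ has trace $k\Tr X$, so
$$\sum_a\det(Z_1,\ldots,XZ_a,\ldots,Z_{k^2})=k\Tr(X)\det(Z_1,\ldots,Z_{k^2}).$$
Let $\tau_j$ be a product of traces of contexts on $V_j$, of total degree $pl_j$. We start with $\Delta(z_1,\ldots,z_{k^2})$ and apply the last identity once for each trace. This gives a combination of contexts which acts on $V_j$ as the scalar $\tau_j$. Its leaves are the variables of $\tau_j$ and $p(2k^2+1)$ constants. The number of constants does not depend on $\tau_j$.

Put $a_j=2(\dim V_j)^2+2$. By \eqref{e:scalar}, we have shown the following. If $\tau=\prod_j\tau_j$, and if $m'_j\ge l_j+a_j+d$ for all $j$, then the function $\tau\,\Gamma(m')$ is a combination of monomials of degree exactly $n_0+p\sum_jm'_j$, in which some leaves are constants.

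\emph{Step 3: the special variables.} Let $K\subset A$ be the common kernel of the linear forms obtained from elements of $T_S$ by fixing all arguments but one. Then $K$ has codimension at most $r_S$. For if $r_S+1$ of these linear forms were independent, we could multiply the corresponding elements of $T_S$ and alternate in $r_S+1$ variables. The result would be non-zero, so $T_S$ would have a shape with more than $r_S$ parts.

Extend a basis of $K$ to a basis of $A$. Assign basis vectors to the special variables, and choose $\phi\in A^*$, so that the resulting number $\gamma(m)=\phi(\Gamma(m))$ is non-zero for some $m$ with all $m_j\ge d$. The variables in one alternating set receive distinct vectors, so at least $b$ special variables receive vectors in $K$. We leave $b$ such variables free, and we write $w\in K^b$ for their assigned values. The other special variables become constants.

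\emph{Step 4: avoiding zeros.} We claim that there is an $L$ with the following property. If $M$ is large and $m\in\N^S$ satisfies $\sum_jm_j\le M-L$, then there is an $m'$ with
\begin{equation}\label{e:nonzero}
m'_j\ge m_j+d\ \text{ for all }j,\qquad\sum_jm'_j=M,\qquad\gamma(m')\ne0 .
\end{equation}

By the Jordan canonical form, on the region where all $m_j\ge d$, the function $\gamma(m)$ is a non-zero linear combination of products $\prod_jm_j^{u_j}\xi_j^{m_j}$. Here $\xi_j$ is a non-zero eigenvalue of $Y_j$. Extend $\gamma$ to $\Z^S$ by this formula. Single out one color, say $1$, and substitute $m_1=M-\sum_{j\ne1}m_j$. Then $\gamma$ becomes a combination of finitely many distinct functions $\prod_{j\ne1}m_j^{u_j}\eta_j^{m_j}$, which are linearly independent. Each coefficient is a combination of sequences $M^u\xi_1^M$, and at least one coefficient is not identically zero.

The Skolem--Mahler--Lech theorem \cite{Lech} says that in characteristic zero, a non-zero combination of sequences $M^u\xi^M$ has only finitely many zeros, provided that no ratio of distinct bases $\xi$ is a root of unity. It applies by Lemma~\ref{l:period}(c). So for large $M$, the function $\gamma$ of $(m_j)_{j\ne1}$ is not identically zero. In each variable it satisfies a linear recurrence with non-zero roots, of order at most some $L_0$ that does not depend on $M$. Therefore it cannot vanish on a cube with $L_0$ integer points on each side. We use the cube whose least corner is $(m_j+d)_{j\ne1}$, and we obtain \eqref{e:nonzero} with $L=|S|(d+L_0)$.

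\emph{Step 5: the count.} Given a large $n\equiv\rho$, let $M=(n-n_0)/p$. By Theorem~\ref{th:local}, we can choose a multiple $n'$ of $p$ such that
$$n-n'=O(1),\qquad\frac{n'}p+\sum_ja_j\le M-L,\qquad\dim T_S(n')\gtrsim n^{t_S}\alpha_S^n .$$
Take $n'+b$ variables. For each subset $I$ of $b$ of them, choose a basis of $T_S(n')$ in the remaining variables which consists of products of traces. For each basis element $\tau$, apply Step 4 with $m_j=l_j+a_j$, and then apply Step 2. We obtain a function
$$\tau\cdot g_{I,\tau}(x_I),\qquad\phi(g_{I,\tau}(w))\ne0,$$
which is a combination of elements of $W(n)$ with $n-n'-b$ arguments held constant.

These functions are linearly independent. Indeed, given a linear relation, set $x_I=w$ for one $I$ and apply $\phi$. A term that belongs to another subset vanishes, because its factor $\tau$ has an argument in $K$. What remains is a relation among the basis elements that belong to $I$. Since the constant arguments can be expanded in a basis of $A$, we conclude that
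$$d^{\,n-n'-b}c_n\ge\binom{n'+b}b\dim T_S(n')\gtrsim n^{b+t_S}\alpha_S^n .\qedhere$$
\end{proof}

\section{The order of growth}\label{s:count}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Every monomial of degree $n+1$ has two leaves that meet at a vertex. So it is obtained from a monomial of degree $n$ by substituting a product for a variable, and
\begin{equation}\label{e:cherry}
c_{n+1}\le|\Omega|\,n(n+1)\,c_n .
\end{equation}
Since $A$ is not nilpotent, it follows that $c_n>0$ for all $n$.

Fix $\rho$ and let $n\equiv\rho$ be large. Let $\cS$ be the family of sets $S$ which are admissible for the empty list, and for which $T_S$ is non-trivial and finitely generated. A set which is $\pi$-admissible for some $\pi$ is also admissible for the empty list. If $\lambda$ has distinct columns of lengths $h_1,\ldots,h_m$, then the irreducible representation of shape $\lambda$ is generated by a vector that alternates in disjoint sets of these sizes. So its isotypic summand in $W(n)$ lies in $W_\pi(n)$. By Proposition~\ref{p:remove} and \eqref{e:module}, for each $\pi$ there is a finite list of pairs $(S,\nu)$, with repetitions, such that
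\begin{equation}\label{e:mult}
m_\lambda\le\sum_{(S,\nu)}m_{\lambda-\nu}(T_S)
\end{equation}
for all such $\lambda$. Each $S$ in the list is $\pi$-admissible and belongs to $\cS$. In particular $\cS$ is not empty.

Let $\alpha$ be the greatest value of $\alpha_S$ for $S\in\cS$. Call $q_S$ a \emph{peak} if $\alpha_S=\alpha$. For such an $S$, Proposition~\ref{p:insert} with the empty list gives
\begin{equation}\label{e:first}
c_n\gtrsim n^{t_S}\alpha^n .
\end{equation}
By \eqref{e:mult} with the empty list, every shape of $W(n)$ has $\lambda/n$ within $O(1/n)$ of some $P_S$. So for any $\epsilon>0$, the shapes for which $\lambda/n$ is not within $\epsilon$ of a peak are negligible. A peak $q$ lies in $P_S$ only if $q=q_S$. We take $\epsilon$ so small that the ball of radius $2\epsilon$ around each peak $q$ misses all of the other polytopes $P_S$, and so that $2\epsilon$ is less than each non-zero coordinate of $q$.

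Fix a peak $q$ with $r$ non-zero coordinates, and consider the shapes with $\lambda/n$ within $\epsilon$ of $q$. Only the sets with $q_S=q$ contribute to \eqref{e:mult}, and they have $r_S=r$ by Theorem~\ref{th:local}. Using the empty list once more, we see that $\lambda$ has boundedly many boxes below row $r$. So there are finitely many possibilities for the list $\pi$ of the column lengths of $\lambda$ that exceed $r$.

Fix one of them, let $b=\sum_i(h_i-r)$, and apply \eqref{e:mult} with this $\pi$. If the pair $(S,\nu)$ contributes, then $\lambda-\nu$ has $r$ parts, so $\nu$ has exactly $b$ boxes below row $r$. By \eqref{e:tail} and Theorem~\ref{th:local}, the contribution of this pair to $\sum m_\lambda f_\lambda$ is
$$O\bigl(n^b\dim T_S(n-|\nu|)\bigr)=O(n^{b+t_S}\alpha^n).$$
But $S$ is $\pi$-admissible and $r_S=r$, so Proposition~\ref{p:insert} says that $c_n\gtrsim n^{b+t_S}\alpha^n$.

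Let $t_\rho$ be the greatest of the finitely many exponents $b+t_S$ that occur here or in \eqref{e:first}. We have shown that $c_n\asymp n^{t_\rho}\alpha^n$ for $n\equiv\rho$. By \eqref{e:cherry}, the value of $\alpha$ for $\rho+1$ is at most its value for $\rho$, so all residues have the same $\alpha$. The arithmetic properties of $\alpha$ and $t_\rho$ come from Theorem~\ref{th:local}.
\end{proof}

\subsection{When does the period matter?}

\begin{proof}[Proof of Theorem~\ref{th:period}]
If $A^2=A$, then substituting $x_1x_{n+1}$ for $x_1$ embeds $W(n)$ in $W(n+1)$. If the annihilator is zero, then $f\mapsto(fx_{n+1},x_{n+1}f)$ embeds $W(n)$ in $W(n+1)^2$. In both cases $t_\rho\le t_{\rho+1}$ for every residue $\rho$, so the exponents are equal.

Now let $A$ be Jordan or alternative. The span $A^k$ of the products of $k$ elements decreases with $k$. Let $A^\infty$ be its eventual value, which is an ideal with nilpotent quotient. Let $\cM=\sum_{k\ge1}B_k$, and let $\cI$ be the ideal of $\cM$ generated by the multiplications by elements of $A^\infty$. Each such multiplication lies in every $B_k$ with $k\ge1$. So each element of $\cI$ lies in $B_k$ for all large $k$.

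Suppose that $\cI$ kills a composition factor $V$ of the $\cM$-module $A$. The split null extension of $A/A^\infty$ by $V$ is a finite-dimensional Jordan or alternative nil algebra. By the theorems of Albert and Zorn \cite{Schafer:book} it is nilpotent, so $\cM$ kills $V$ as well. It follows that $\cM/\cI$ is nilpotent.

For an active color $j$, the idempotent $e_j$ lies in $\cM$ by \eqref{e:ideal}, and therefore in $\cI$. So it lies in $B_k$ for all large $k$. In a $\pi$-tree with the mark $e_j$, write $e_j=e_je_j$, and replace the second factor by a suitable context of degree $k$ in new variables. The alternation remains non-zero, and we can choose $k$ modulo $p$ freely. Thus the admissibility of a set with an active color does not depend on $\rho$. The lower bound from Proposition~\ref{p:insert} that attains $t_\rho$ then holds in every residue class, so the exponents are equal.

For the example, let $A$ have the basis $h,u,u',v_0,v_1,w,z$, and let the non-zero products be
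$$hv_0=v_1,\qquad hv_1=v_0,\qquad uu'=v_0,\qquad wv_0=z .$$
Since $A^2A=0$, a non-zero monomial has the form $x_{i_1}(x_{i_2}(\cdots(x_{i_{n-1}}x_{i_n})))$. Let $n\ge4$, and evaluate it on basis vectors. For a non-zero value, the first argument must be $h$ or $w$, the last two must be $(h,v_0)$, $(h,v_1)$, or $(u,u')$, and all others must be $h$. So the monomial depends only on the triple $(i_1,i_{n-1},i_n)$.

If $n$ is odd, then the arguments $w,h,\ldots,h,u,u'$ give the value $z$. Permutations of them distinguish all of the triples, so $c_n=n(n-1)(n-2)$. If $n$ is even, these arguments give $0$. Each monomial is then the sum of a map that depends only on $(i_1,i_n)$ and one that depends only on $(i_{n-1},i_n)$, so $c_n\le2n(n-1)$. Permutations of the arguments $w,h,\ldots,h,v_0$ distinguish the pairs $(i_1,i_n)$, so $c_n\ge n(n-1)$.
\end{proof}

\section{Generalizations}\label{s:general}

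We proved Theorem~\ref{th:main} for any finite set of bilinear products, so it applies as it stands to Poisson algebras and similar structures. It also applies to identities with operators. Let $\mathcal H\subset\End(A)$ be a unital subalgebra, and allow its elements to be inserted anywhere in a monomial. For $n\ge2$, the resulting maps span the same space as the ordinary monomials in the products
$$(x,y)\mapsto\eta_0\bigl(\eta_1(x)\,\eta_2(y)\bigr),$$
where the $\eta_i$ range over a basis of $\mathcal H$. We can take $\mathcal H$ to be generated by the projections of a grading, by an involution, or by the action of a Hopf algebra.

\begin{corollary}
The conclusion of Theorem~\ref{th:main} holds for the graded codimensions, the codimensions with involution, and the Hopf codimensions of a finite-dimensional, non-nilpotent algebra with the corresponding structure. In particular, it holds for both the ordinary and the graded codimensions of every finite-dimensional, non-nilpotent Lie superalgebra.
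\end{corollary}

\subsection{What we did not prove}\label{s:open}

Our upper and lower bounds have different constants. The lower bound spends a bounded number of leaves on constants, and the upper bound replaces $W(n)$ by a larger space that is closed under multiplication by traces. Each step can change the dimension by a bounded factor. We expect that the constant nonetheless exists.

\begin{conjecture}
In Theorem~\ref{th:main}, one can choose $p$ so that $c_n/n^{t_\rho}\alpha^n$ converges in each residue class.
\end{conjecture}

A proof would have to go beyond the leading behavior of the multiplicities inside the polytope $P$. When $\ell$ is not identically zero on $P$, formula \eqref{e:gauss} concentrates the random shape within a bounded distance of a wall. The individual layers of shapes along that wall can then all affect the constant.

\end{document}
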